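\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\V}{\mathcal{V}}

\begin{document}

\title{Voronoi complexity for polytopic norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The worst-case complexity of the Voronoi diagram of $n$ points in general
position is determined, up to a polylogarithmic factor, for every polytopic
norm on $\bR^d$. The exponent of $n$ is the greatest length of a sequence of
proper faces of the dual ball in which each face is cut by a hyperplane
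containing its predecessors. The Euclidean bound $O(n^{\lceil d/2\rceil})$
fails in every dimension $d\geq4$. The worst polytopic norms give
$\Theta(n^{d-1})$, the $\ell^1$ norm on $\bR^4$ gives $\Theta(n^3)$, and the
exponent for the $\ell^1$ norm on $\bR^d$ is $d-\Theta(d/\log d)$.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

A basic open problem in computational geometry asks how many faces the Voronoi
diagram of $n$ points in $\bR^d$ can have when the norm is not Euclidean. In
the Euclidean case the answer is $\Theta(n^{\lceil d/2\rceil})$ (see Klee
\cite{Klee}). For points in general position, Boissonnat, Sharir, Tagansky and
Yvinec \cite{BSTY} obtained the same order for the $\ell^\infty$ norm, for
simplicial distance functions, and for the $\ell^1$ norm on $\bR^3$. This left
the question of whether the Euclidean bound persists when $d\geq4$, for the
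$\ell^1$ norm or for polytopic norms in general. We show that it does not, and
we find the correct exponent for every polytopic norm.

For an arbitrary fixed polytope the complexity is linear in the plane, by Chew
and Drysdale \cite{CD}, and quadratic in $\bR^3$, by Icking and Ma \cite{IM}.
In higher dimensions the best general upper bound known to us is the envelope
bound $O(n^d\alpha(n))$ of Edelsbrunner \cite{Ede}, where $\alpha$ is the
inverse Ackermann function. See Criado, Joswig and Santos \cite{CJS} for more
recent work on these diagrams. Aronov \cite{Aro} obtained the lower bound
$\Omega(n^{d-1})$ for sites which are flats, but we know of no earlier example
of a polytopic norm for which points in general position exceed the Euclidean
order.

Our main result (Theorem \ref{Main}) attaches an integer $\tau$ to the dual
unit ball and shows that the worst-case complexity lies between $cn^\tau$ and
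$Cn^\tau(\log n)^C$. The largest possible value of $\tau$ is $d-1$, and in this
case we remove the logarithms (Theorem \ref{Extremal}). For the $\ell^1$ norm
we find that $\tau=3$ when $d=4$ and that $\tau=d-\Theta(d/\log d)$ in general
(Theorem \ref{L1}).

The approach comes from the framework colourings of Kitson and Power
\cite[Section 4]{KP}. They colour each bar of a framework by the facet which
determines its length. The rigidity matrix then depends only on the colours,
and a small translation of part of the framework which is orthogonal to certain
colours preserves all bars of those colours at once. We regard an empty ball as
a coloured star framework. A single flex then carries a whole family of empty
balls past a row of new sites without disturbing their existing contacts, and
this multiplies the complexity by a factor of order $n$. The upper bound says
that there is no other way to gain such a factor. Its proof uses the dyadic
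decomposition familiar from range trees, in the spirit of the semilinear
incidence bounds of \cite{BCSTT}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Empty balls}

Fix $d\geq2$ and a polytopic norm on $\bR^d$. Let $Q$ be the dual unit ball and
$\F$ its set of vertices, so that $\|x\|=\max_{f\in\F}f(x)$. Faces of $Q$ are
always non-empty and proper, and $f\in F$ means that $f$ is a vertex of the face
$F$. Unless stated otherwise, constants depend only on the norm.

Let $S\subset\bR^d$ be a set of $n$ points, called \emph{sites}. We identify
the ball of centre $x$ and radius $r$ with $y=(x,r)\in\bR^{d+1}$. For a linear
functional $f$ on $\bR^d$ write $\hat f(x,r)=f(x)+r$. Then
\begin{equation}\label{Basic}
\|p-x\|-r=\max_{f\in\F}\big(f(p)-\hat f(y)\big).
\end{equation}

\begin{definition}
A ball $y=(x,r)$ is \emph{empty} if $\|p-x\|\geq r$ for all $p\in S$, where
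negative $r$ is allowed. A \emph{contact} of $y$ is a pair
$(p,f)\in S\times\F$ with $f(p-x)=\|p-x\|=r$. We then say that $y$
\emph{touches} $p$ with \emph{colour} $f$. The \emph{rigidity matrix} $R(y)$
has a row $\hat f$ for each contact $(p,f)$. A \emph{corner} is an empty ball
whose rigidity matrix has rank $d+1$.
\end{definition}

\begin{remark}\label{Local}
Let $y$ be empty and let $w\in\bR^{d+1}$ be small. By \eqref{Basic}, the signs
of the entries of $R(y)w$ determine whether $y+w$ is empty, and they determine
its contacts. There are at most $3^{|\F|}$ sign patterns and each occupies a
convex cone.
\end{remark}

The empty balls with at least one contact form the graph of the function
$x\mapsto\min_{p\in S}\|p-x\|$, which we identify with $\bR^d$. A
\emph{Voronoi face} is a connected component of the set of empty balls touching
exactly a given non-empty set of sites. A \emph{cell} is a connected component
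of the set of empty balls with exactly a given non-empty set of contacts. Thus
the cells are the flat pieces of the Voronoi faces. Our upper bounds count
cells and our lower bounds count Voronoi faces, so the results hold for either
measure of complexity.

\begin{definition}
The set $S$ is in \emph{general position} if
\begin{enumerate}
\item each $f\in\F$ is injective on $S$, and
\item for each ball of positive radius, the spaces
$W_p=\operatorname{span}\{\hat f:(p,f)\text{ is a contact}\}$, $p\in S$, form a
direct sum.
\end{enumerate}
We write $\V(n)$ for the greatest number of cells determined by $n$ sites in
general position.
\end{definition}

In general position a ball touches at most $d+1$ sites. Both conditions hold
outside finitely many hyperplanes of $(\bR^d)^n$. Indeed, for each set of
contacts which violates (2) fix a non-trivial relation
$\sum_p(\lambda_p,\gamma_p)=0$ with $(\lambda_p,\gamma_p)\in W_p$. If $(x,r)$
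has these contacts then $\lambda_p(p-x)=\gamma_pr$ for each $p$. Hence
$\sum_p\lambda_p(p)=0$, and since $r>0$ not every $\lambda_p$ is zero.

\begin{lemma}\label{Corners}
The number of cells is at most $3^{|\F|}$ times the number of corners.
\end{lemma}

\begin{proof}
By Remark \ref{Local} a corner lies in the closure of at most $3^{|\F|}$ cells.
Let $\Gamma$ be a cell. The sets $\overline\Gamma\cap\{r\leq r_0\}$ are
compact, so $(r,x_1,\ldots,x_d)$ has a lexicographic minimum on
$\overline\Gamma$, at $y$ say. Suppose that $R(y)w=0$. By Remark \ref{Local}
there is an $\epsilon>0$ such that $y'+[-\epsilon,\epsilon]w\subseteq\Gamma$
for all $y'\in\Gamma$ near $y$. Thus $y\pm\epsilon w\in\overline\Gamma$, which
forces $w=0$. Hence $y$ is a corner.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Polytopic norms}

In this section we determine the exponent of $\V(n)$ for an arbitrary polytopic
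norm. Say that $w\in\bR^{d+1}$ \emph{vanishes} on a face $F$ of $Q$ if
$\hat f(w)=0$ for all $f\in F$, and that $w$ \emph{cuts} $F$ if
$\hat f(w)>0>\hat g(w)$ for some $f,g\in F$.

\begin{definition}
Faces $F_1,\ldots,F_t$ of $Q$ form a \emph{cutting sequence} if for each $i$
there is a vector $w_i$ which vanishes on $F_1,\ldots,F_{i-1}$ and cuts $F_i$.
The \emph{cutting number} $\tau$ is the greatest length of a cutting sequence.
\end{definition}

Every affine function on the dual space has the form $f\mapsto\hat f(w)$. The
condition is therefore that some affine hyperplane contains
$F_1,\ldots,F_{i-1}$ and has vertices of $F_i$ strictly on both sides. The
spaces
\[
V_0=0,\qquad V_i=\operatorname{span}\{\hat f:f\in F_j,\ j\leq i\}
\]
increase strictly, so $\tau$ is finite, and clearly $\tau\geq1$.

\begin{remark}\label{Short}
Call the index $i$ \emph{short} if $\dim V_i=\dim V_{i-1}+1$, and \emph{long}
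otherwise. There is always a relative interior point $h$ of $F_i$ with
$\hat h(w_i)=0$. If $i$ is short then $\hat h\in V_{i-1}$, so $h$ lies in the
affine hull of $F_1,\ldots,F_{i-1}$.
\end{remark}

\begin{example}
For the $\ell^\infty$ norm $Q$ is the cross-polytope with vertices $\pm e_i$.
The affine hull of a set of vertices is either the affine hull of a face or a
coordinate subspace, so it contains every face whose relative interior it
meets. Thus no index is short and $2\tau\leq d+1$. Pairing off consecutive
members of the affinely independent list $e_1,\ldots,e_d,-e_1$ shows that
$\tau=\lceil d/2\rceil$, which is the exponent found in \cite{BSTY}.
\end{example}

\begin{theorem}\label{Main}
For every polytopic norm on $\bR^d$, $d\geq2$, there are constants $c,C>0$
such that
\[
c\,n^\tau\leq\V(n)\leq C\,n^\tau(\log n)^C
\]
for all sufficiently large $n$.
\end{theorem}

The lower bound is a direct construction. For the upper bound we show that an
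excess of corners yields approximate flexes, and that these can be corrected to
give a cutting sequence.

\begin{proposition}\label{Lower}
If there is a cutting sequence of length $t$ then for every $m$ there is a
non-empty open set of configurations of $tm$ sites with at least $m^t$ Voronoi
faces.
\end{proposition}

\begin{proof}
Let $F_i$ and $w_i=(u_i,\sigma_i)$ be as in the definition. Choose a unit
vector $c_i$ such that $f(c_i)=1$ for exactly those $f\in\F$ which lie in
$F_i$. Put $v_i=u_i+\sigma_ic_i$, so that $f(v_i)=\hat f(w_i)$ for $f\in F_i$.
Choose $f_i\in F_i$ with $f_i(v_i)\neq0$, and a unit vector $b_i$ at which
$f_i$ is the only member of $\F$ with value $1$. Let $a_i$ be a small positive
multiple of $b_i-c_i$. Then
\begin{equation}\label{Strict}
\begin{aligned}
f(a_i)<f_i(a_i)&=0 &&\text{for } f\in F_i,\ f\neq f_i,\\
\max_{f\in F_i}f(a_i+kv_i)&>0 &&\text{for } k\in\bZ\setminus\{0\},
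\end{aligned}
\end{equation}
where the second line holds because $w_i$ cuts $F_i$. For small $\epsilon>0$
put $\rho_i=\epsilon^{t+1-i}$ and take the sites
\[
p_{ij}=c_i+\rho_i(a_i+jv_i),\qquad 1\leq i\leq t,\quad 1\leq j\leq m.
\]
They are distinct since the $c_i$ are distinct and $v_i\neq0$.

Fix $j_1,\ldots,j_t\in\{1,\ldots,m\}$ and consider a ball
$y=(0,1)+\sum_l\rho_ls_lw_l$. As $w_l$ vanishes on $F_i$ for $l>i$, we have
\[
\rho_i^{-1}\big(f(p_{ij})-\hat f(y)\big)
=f\big(a_i+(j-s_i)v_i\big)-\sum_{l<i}\epsilon^{i-l}s_l\hat f(w_l),
\qquad f\in F_i.
\]
Choose $s_1,\ldots,s_t$ successively so that this is zero when $f=f_i$ and
$j=j_i$. Then $s_i\to j_i$ as $\epsilon\to0$. Also $y\to(0,1)$ and
$p_{ij}\to c_i$, so $f(p_{ij})<\hat f(y)$ for $f\notin F_i$ once $\epsilon$ is
small. By \eqref{Basic} and \eqref{Strict} the ball $y$ is then empty, and its
contacts are exactly $(p_{ij_i},f_i)$, $1\leq i\leq t$. We obtain $m^t$
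distinct Voronoi faces.

The matrix $(\hat f_i(w_l))$ is triangular with non-zero diagonal, so the rows
of $R(y)$ are independent. The contact equations can therefore be solved near
$y$ after any small perturbation of the sites. The remaining conditions are
strict inequalities, so all $m^t$ faces persist.
\end{proof}

Call two distinct members of $\F$ \emph{neighbours} if they lie in a common
face of $Q$.

\begin{lemma}\label{Chain}
For every $m$ there is a number $K$, depending only on $m$ and the norm, with
the following property. Let $y_1,\ldots,y_K$ be empty balls which touch a
common site $q$. Suppose that $y_a$ touches a site $p_a\neq q$ with colour $f$,
where $f(p_1)<\cdots<f(p_K)$. Then there are a neighbour $g$ of $f$ and a set
of $m$ indices such that $\hat g(y_b)\leq g(p_a)$ for all $a<b$ in this set.
\end{lemma}

\begin{proof}
Let $a<b$. Since $y_b$ is empty, some $g\in\F$ satisfies
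$\hat g(y_b)\leq g(p_a)$, and $g\neq f$ because $\hat f(y_b)=f(p_b)>f(p_a)$.
Label the pair with such a $g$, using a neighbour of $f$ whenever possible. By
Ramsey's theorem we may pass to a subsequence $y_1,\ldots,y_{k+1}$ in which all
pairs have the same label $g$, where $k\geq\max(m,3)$ is as large as we wish.
Write $y_a=(x_a,r_a)$ and note that $r_a>0$.

Suppose that $g$ is not a neighbour of $f$. Then $g\leq1-\gamma$ on the facet
$\{f=1\}$ of the unit ball, for some constant $\gamma\in(0,1]$, and so
\begin{equation}\label{Far}
\hat g(y_b)-g(p_b)\geq\gamma r_b.
\end{equation}
The intervals $[g(p_b),\hat g(y_b)]$ with $a\leq b\leq k$ have disjoint
interiors. As $g(q)\leq\hat g(y_{k+1})$, they lie in $[g(q),\hat g(y_a)]$,
which has length at most $2r_a$. Thus $T_a=r_a+\cdots+r_k$ satisfies
$\gamma T_a\leq2r_a$. It follows that $T_{a+1}\leq(1-\gamma/2)T_a$, and so
\begin{equation}\label{Decay}
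r_k\leq(2/\gamma)(1-\gamma/2)^{k-2}r_2.
\end{equation}

The facet $\{f=1\}$ is cut out of its hyperplane by the neighbours of $f$. The
polyhedron
\[
B=\{u:|f(u)|\leq1,\ e(u)\leq1\text{ for all neighbours $e$ of $f$}\}
\]
has the same recession cone as this facet and so is bounded. Let
$a\in\{1,2\}$. By the choice of labels, $e(p_a-x_k)<r_k$ for every neighbour
$e$ of $f$. Moreover
\[
f(x_k)-r_k\leq f(q)\leq\hat f(y_a)=f(p_a)<f(x_k)+r_k.
\]
Hence $p_1,p_2\in x_k+r_kB$. Now \eqref{Far} gives
$\gamma r_2\leq g(p_1)-g(p_2)\leq r_k\operatorname{diam}B$, which contradicts
\eqref{Decay} when $k$ is large.
\end{proof}

\begin{lemma}\label{Rounding}
For $1\leq j\leq t$ let $f_j,g_j$ be vertices of a face $F_j$ of $Q$. Suppose
that for every $\eta>0$ there are $w_1,\ldots,w_t\in\bR^{d+1}$ such that, for
all $j$ and all $l\neq j$,
\begin{gather}
\hat f_j(w_j)>0>\hat g_j(w_j),\qquad \hat f_j(w_l)=0,\label{A}\\
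|\hat e(w_l)|\leq\eta\,|\hat g_j(w_j)|\quad\text{for all } e\in F_j.\label{B}
\end{gather}
Then $t\leq\tau$.
\end{lemma}

\begin{proof}
We prove a more general statement. Call indices as above \emph{ordinary}, and
allow also \emph{single} indices $j$, for which $F_j=\{g_j\}$ and \eqref{A} is
replaced by $\hat g_j(w_j)\neq0$. We claim that, after reordering the indices,
there are faces $G_j\subseteq F_j$ and vectors $v_j$ such that $v_j$ vanishes
on $G_1,\ldots,G_{j-1}$, cuts $G_j$ if $j$ is ordinary, and does not vanish on
$G_j=F_j$ if $j$ is single. The proof is by induction on $t$ plus the number of
ordinary indices, the case $t=0$ being trivial.

Write $|w|_j=\max_{e\in F_j}|\hat e(w)|$. Along a suitable sequence $\eta\to0$
the same index $j$ maximises $|w_j|_j$. By \eqref{B},
$|w_j|_l\leq\eta|w_l|_l\leq\eta|w_j|_j$ for $l\neq j$. We may therefore assume
that the values of $w_j/|w_j|_j$ converge at all vertices of $F_1,\ldots,F_t$.
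The range of a linear map is closed, so the limits are the values of some
vector $\bar w$. This vector vanishes on $F_l$ for $l\neq j$, and not on $F_j$.

If $j$ is single, or if $\bar w$ cuts $F_j$, apply the induction hypothesis to
the other indices and place $j$ last, with $G_j=F_j$ and $v_j=\bar w$.

Otherwise, since $\hat f_j(\bar w)\geq0\geq\hat g_j(\bar w)$, there is an
$h\in\{f_j,g_j\}$ with $\hat h(\bar w)=0$. The edges of $F_j$ at $h$ affinely
span $F_j$, so one of them, $[h,e]$ say, has $\hat e(\bar w)\neq0$. Replace
$F_j$ by $\{h\}$ and declare $j$ single. The hypotheses still hold, by
\eqref{A} if $h=f_j$ and by \eqref{B} if $h=g_j$, so the induction hypothesis
applies. In the resulting sequence enlarge $G_j=\{h\}$ to $[h,e]$. Adding a
multiple of $\bar w$ to a vector changes its value at $e$ arbitrarily, and does
not change its values at $h$ or on $G_l$ for $l\neq j$. We can therefore make
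$v_j$ cut $[h,e]$ and make every later vector vanish on $[h,e]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
For the lower bound apply Proposition \ref{Lower} with $t=\tau$ and
$m=\lfloor n/\tau\rfloor$, place any remaining sites far away, and perturb into
general position. For the upper bound it suffices, by Lemma \ref{Corners}, to
count corners.

\emph{Step 1: classes of corners.}
For each corner $y$ list the sites it touches as $p_1(y),\ldots,p_k(y)$, where
$k\leq d+1$. A corner is determined by its contacts, so there are $O(n^{d+1})$
corners. For $e\in\F$ let $Z_e$ be the set of all numbers $e(p)$ and
$\hat e(y)$, with $p$ a site and $y$ a corner. For $i=0,1,\ldots$ divide $Z_e$,
starting from the left, into \emph{blocks of level $i$} consisting of $2^i$
consecutive elements, with the last block possibly shorter.

For each $j$ and $e$ take the least level at which $e(p_j(y))$ and $\hat e(y)$
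lie in one block. This level is $O(\log n)$. Let $\Delta_{j,e}(y)$ be the convex
hull of that block and $|\Delta_{j,e}(y)|$ its length. Classify the corners
according to $k$, the set of colours with which each $p_j(y)$ is touched, and
all of these levels. There are $O((\log n)^{(d+1)|\F|})$ classes, so it is
enough to show that each class $X$ has $O(n^\tau)$ members. A member of $X$ is
determined by its list of sites, and we may assume that $k>\tau$. Fix one
colour $f_j$ with which each $y\in X$ touches $p_j(y)$.

The following hold for $y,y'\in X$.
\begin{itemize}
\item[(a)] If $p_j(y)=p_j(y')$ then $\Delta_{j,e}(y)=\Delta_{j,e}(y')$.
\item[(b)] If $p_j(y)\neq p_j(y')$ and $\hat e(y')\leq e(p_j(y))$ then
$\Delta_{j,e}(y')$ lies strictly to the left of $\Delta_{j,e}(y)$.
\end{itemize}
Statement (a) is clear. For (b) we need only see that the two blocks differ. At
level $0$ this follows from general position. At a positive level $e(p_j(y))$
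lies in the left sub-block of its block and $\hat e(y')$ lies in the right
sub-block of its block, so equal blocks would give $e(p_j(y))<\hat e(y')$.

\emph{Step 2: tight corners.}
Let $M$ be a large integer, to be fixed in Step 3. Let
$I\subseteq\{1,\ldots,k\}$ have $\tau+1$ elements and let $j\in I$. Call
$y\in X$ \emph{$(I,j)$-loose} if there are a corner $y'\in X$, a neighbour $g$
of $f_j$ and a choice of sign $w=\pm(y'-y)$ such that $p_l(y')=p_l(y)$ for all
$l\in I\setminus\{j\}$ and
\[
\hat f_j(w)>0>\hat g(w),\qquad |\hat g(w)|\geq M\,|\Delta_{j,g}(y)|.
\]
Otherwise call $y$ \emph{$(I,j)$-tight}. Let $K$ be given by Lemma \ref{Chain}
for $m=2M+3$. We claim that, among the $(I,j)$-tight corners with prescribed
sites $p_l$ for $l\in I\setminus\{j\}$, the site $p_j$ takes fewer than $K$
values.

Suppose not. These corners touch a common site, since $\tau\geq1$. By Lemma
\ref{Chain} and (b) we find $2M+3$ of them, and a neighbour $g$ of $f_j$, such
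that the intervals $\Delta_{j,g}$ are disjoint and move to the left as
$\hat f_j$ increases. Let $y$ be one of these with the shortest interval. At
least $M$ of the intervals lie strictly between that of $y$ and that of one of
the two end members $y'$. This shows that $y$ is $(I,j)$-loose, a
contradiction.

\emph{Step 3: for each $I$, every corner in $X$ is $(I,j)$-tight for some $j$.}
Suppose that $y$ is $(I,j)$-loose for all $j\in I$, with associated data
$y'_j,g_j,w_j$. Let $F_j$ be the smallest face containing $f_j$ and $g_j$. For
$l\neq j$ both $y$ and $y'_l$ touch $p=p_j(y)$ with colour $f_j$, so \eqref{A}
holds.

The point $(f_j+g_j)/2$ lies in the relative interior of $F_j$, and so it is a
convex combination $\sum_{e\in F_j}\theta_ee$ with all $\theta_e>0$. For
$z\in\{y,y'_l\}$ the numbers $\hat e(z)-e(p)$ are non-negative, and by (a),
\[
\sum_{e\in F_j}\theta_e\big(\hat e(z)-e(p)\big)
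=\tfrac12\big(\hat g_j(z)-g_j(p)\big)\leq\tfrac12|\Delta_{j,g_j}(y)|.
\]
Hence $|\hat e(w_l)|\leq C_0|\Delta_{j,g_j}(y)|$ for $e\in F_j$, where $C_0$
depends only on the norm. Thus \eqref{B} holds with $\eta=C_0/M$. There are
finitely many lists of $\tau+1$ pairs of neighbours, and by Lemma
\ref{Rounding} none of them satisfies \eqref{A} and \eqref{B} once $\eta$ is
small enough. We obtain a contradiction by fixing $M$ sufficiently large,
depending only on the norm.

\emph{Step 4: counting.}
Given $y\in X$, start with $J=\{1,\ldots,k\}$. While $|J|>\tau$, choose
$I\subseteq J$ with $\tau+1$ elements and $j\in I$ such that $y$ is
$(I,j)$-tight, and delete $j$ from $J$. There are $O(1)$ possible sequences of
pairs $(I,j)$, and at most $n^\tau$ choices for the sites with surviving
indices. By Step 2 the other sites can be recovered in reverse order of
deletion with fewer than $K$ choices each. Hence $|X|=O(n^\tau)$.
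\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Extremal norms}

We next find the exact order of growth for the worst polytopic norms in each
dimension. The case $d=3$ is the theorem of Icking and Ma \cite{IM}.

\begin{example}\label{Worst}
Choose distinct points $u,u',u_1,\ldots,u_{d-2}$, in this order, on an open
half of the unit circle in $\bR^2$. Let $Q\subset\bR^2\times\bR^{d-2}$ be the
convex hull of the points $(\pm u,0)$, $(\pm u',0)$ and $(\pm u_i,\pm e_i)$,
with independent signs. The segments
\[
F_1=[u,u']\times\{0\},\qquad
F_{i+1}=\{u_i\}\times[-e_i,e_i]\quad(1\leq i\leq d-2)
\]
are faces of $Q$, being preimages of faces of its projection to $\bR^2$. The
$i$th coordinate of $\bR^{d-2}$ changes sign on $F_{i+1}$ and is zero on the
other segments. Thus $F_1,\ldots,F_{d-1}$ is a cutting sequence.
\end{example}

\begin{theorem}\label{Extremal}
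Every polytopic norm on $\bR^d$, $d\geq2$, satisfies $\V(n)=O(n^{d-1})$ and
$\tau\leq d-1$. If $\tau=d-1$, as in Example \ref{Worst}, then
$\V(n)=\Theta(n^{d-1})$.
\end{theorem}

We use an elementary form of the critical point inequality for polyhedra (see
Banchoff \cite{Ban}). For a point $y$ of a polyhedral set $Y$ let $T_y$ be the
cone which coincides with $Y-y$ near the origin.

\begin{lemma}\label{Sweep}
Let $Y$ be a connected union of closed faces of a finite hyperplane arrangement
which has a vertex. Let $\lambda$ be a linear function which is injective on the
vertices and non-constant on each edge. For a vertex $y\in Y$ let $c(y)$ be the
number of components of $T_y\cap\{\lambda<0\}$. Then $\sum_y(1-c(y))\leq1$.
\end{lemma}

\begin{proof}
For $s\in\bR$ form a graph whose nodes are the closed faces $A\subseteq Y$ with
$\inf_A\lambda<s$, two nodes being joined when one contains the other. Its
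components correspond to those of $Y\cap\{\lambda<s\}$. The graph changes only
when $s$ passes $\lambda(y)$ for a vertex $y\in Y$. The new nodes all contain
$y$, so they are connected through the node $\{y\}$. An old node joined to a new
one contains $y$, and so has points arbitrarily near $y$ with
$\lambda<\lambda(y)$. Thus the new nodes are joined to at most $c(y)$ old
components, and the number of components increases by at least $1-c(y)$. This
number is initially non-negative and finally equal to $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Extremal}]
Let $\E\subset\bR^{d+1}$ be the set of empty balls, which is connected. For a
site $p$ and distinct $f,g\in\F$ let $\E_{p,f,g}$ be the set of empty balls
which touch $p$ with both colours. It lies in an affine subspace of dimension
$d-1$. It is star-shaped about $(p,0)$, because an empty ball stays empty when
it is shrunk towards a point of its boundary.

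Let $Y$ be any one of these sets. Within $\bR^{d+1}$, or the affine subspace
just described, it is a union of closed faces of the arrangement induced by the
hyperplanes $\hat e(y)=e(q)$, $e\in\F$, $q\in S$. Call a corner $y\in Y$
\emph{simple in $Y$} if $T_y$ is a simplicial cone. We claim that
\begin{equation}\label{Simple}
\#\{\text{corners simple in $Y$}\}
=O\big(1+\#\{\text{other corners in $Y$}\}\big).
\end{equation}
By Remark \ref{Local} there are $O(1)$ possible cones $T_y$. Fix a simplicial
one, $T$, and apply Lemma \ref{Sweep} to a generic $\lambda$ which is positive
on $T\setminus\{0\}$. If $T_y=T$ then $c(y)=0$. At the other simple corners
$c(y)\leq1$, by convexity, and at every corner $c(y)\leq3^{|\F|}$. If $y$ is not
a corner then, as $\lambda$ is generic, there is a $w\in\ker R(y)$ with
$\lambda(w)<0$. Since $T_y+\bR w=T_y$, the set $T_y\cap\{\lambda<0\}$ is
star-shaped about $w$ and $c(y)=1$. Summing over the choices of $T$ gives
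\eqref{Simple}.

By general position a corner in $\E_{p,f,g}$ touches at most $d-1$ sites
besides $p$. If it touches $d-1$ of them then each has a single contact and
$\dim W_p=2$, so the corner is simple in $\E_{p,f,g}$. The remaining corners
are determined by contacts with $p$ and at most $d-2$ other sites, so there are
$O(n^{d-2})$ of them. By \eqref{Simple} the set $\E_{p,f,g}$ contains
$O(n^{d-2})$ corners. Summing over $p,f,g$, there are $O(n^{d-1})$ corners at
which some site has two colours. All other corners are simple in $\E$, so
\eqref{Simple} and Lemma \ref{Corners} give $\V(n)=O(n^{d-1})$. The other
assertions follow from the lower bound in Theorem \ref{Main}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{$\ell^1$ norms}

Let $\tau_d$ be the cutting number of $(\bR^d,\|\cdot\|_1)$. Cutting sequences
are preserved by affine bijections, so in this section we take $Q=[0,1]^d$. We
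write a face as a word in $0,1,*$, with $*$ marking its free coordinates.

\begin{example}\label{Four}
In $[0,1]^4$ the faces
\[
(*,0,0,0),\qquad(0,*,1,1),\qquad(0,0,*,*)
\]
form a cutting sequence, with hyperplanes $2x_1=1$, $2x_2=x_3$ and $x_3=x_4$.
In the construction of Proposition \ref{Lower}, the first two clusters of sites
produce quadratically many Voronoi faces parallel to $(0,0,1,-1)$. The third
cluster is a row of sites in this direction, and it interrupts each of these
faces linearly many times.
\end{example}

\begin{theorem}\label{L1}
The following hold for the $\ell^1$ norm on $\bR^d$.
\begin{enumerate}
\item If $d=4$ then $\V(n)=\Theta(n^3)$.
\item $\tau_d\geq\lfloor(2d+1)/3\rfloor$. In particular
$\tau_d>\lceil d/2\rceil$ for $d=4$ and for all $d\geq6$.
\item $\tau_d=d-\Theta(d/\log d)$ as $d\to\infty$, with absolute implied
constants.
\end{enumerate}
\end{theorem}

The two halves of (3) are given by the next two lemmas. The logarithmic gain is
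analogous to that in coin-weighing problems \cite{Lin}.

\begin{lemma}\label{Tensor}
If $r\geq1$ and $3^r\leq d\leq3^r+r3^{r-1}$ then $\tau_d\geq d-3^r$.
\end{lemma}

\begin{proof}
Let $A=\{1,2,3\}$. For $a\in A$ put $\bar a=A\setminus\{a\}$, let $\delta_a$ be
the unit mass at $a$, and let
$\mu_a=\frac12(\delta_1+\delta_2+\delta_3)-\delta_a$. Then $\mu_a(\bar b)$ is
$1$ if $a=b$ and $0$ otherwise. For a word $v$ in the letters of $A$ write
$\bar v$, $\delta_v$ and $\mu_v$ for the corresponding product set and product
measures. Call the $3^r$ sets $\bar v$, $v\in A^r$, \emph{basic}. Their
indicator functions form a basis for the functions on $A^r$, with dual basis
$(\mu_v)$.

For $1\leq s\leq r$, $u\in A^{s-1}$ and $v\in A^{r-s}$ define
\[
T_{s,u,v}=\{u\}\times\{1\}\times\bar v,\qquad
z_{s,u,v}=\delta_u\otimes\mu_2\otimes\mu_v.
\]
Computing factor by factor, $z_{s,u,v}$ takes the value $0$ or $1$ on each
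basic set and on each $T_{s',u',v'}$ with $s'<s$. On $T_{s,u',v'}$ it takes the
value $\frac12$ if $(u',v')=(u,v)$, and $0$ otherwise. Select $t=d-3^r$ of
these $r3^{r-1}$ pairs and list them as $(T_1,z_1),\ldots,(T_t,z_t)$ with $s$
non-increasing. Let $T_{t+1},\ldots,T_d$ be the basic sets. Then
$z_i(T_i)=\frac12$, and $z_i(T_j)\in\{0,1\}$ for $j>i$. Hence
\[
F_i=\big(0,\ldots,0,*,z_i(T_{i+1}),\ldots,z_i(T_d)\big),\qquad 1\leq i\leq t,
\]
is an edge of the cube. Write $1_{T_i}=\sum_{j>t}\beta_{ij}1_{T_j}$. The
hyperplane $x_i=\sum_{j>t}\beta_{ij}x_j$ contains $F_l$ for all $l<i$, and it
meets $F_i$ exactly in its midpoint. Thus $F_1,\ldots,F_t$ is a cutting
sequence.
\end{proof}

\begin{lemma}\label{Lattice}
If $\kappa=d+1-\tau_d$ then $d+1\leq3\kappa+\frac12\kappa\log_2\kappa$.
\end{lemma}

\begin{proof}
Take a cutting sequence $F_1,\ldots,F_t$ with $t=\tau_d$, and let $k$ be the
number of long indices. The index $1$ is long and $t+k\leq\dim V_t\leq d+1$, so
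$1\leq k\leq\kappa$. Choose one vertex from each face with a long index. Let
$L$ be the $d\times k$ matrix with these columns, and let
$\ell_1,\ldots,\ell_d\in\{0,1\}^k$ be its rows. Let $J_i$ be the set of
coordinates which are free in at least one of $F_1,\ldots,F_i$.

Every point in the affine hull of $F_1,\ldots,F_i$ agrees outside $J_i$ with a
vector of the form $Lz$, $z\in\bR^k$. This follows by induction on $i$. Indeed,
outside $J_i$ all points of $F_i$ agree with the chosen vertex if $i$ is long,
and with the point $h$ of Remark \ref{Short} if $i$ is short.

Let $i$ be short. There is a coordinate $a\in J_i\setminus J_{i-1}$, for
otherwise the affine hull of the earlier faces would contain $h$ and all the
directions of $F_i$, and hence $F_i$ itself. Choose $z$ such that $Lz$ agrees
with $h$ outside $J_{i-1}$. Then $0<\ell_a\cdot z<1$, while
$\ell_b\cdot z\in\{0,1\}$ for all $b\notin J_i$. Therefore $\ell_a$ does not
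belong to the subgroup of $\bZ^k$ generated by the $\ell_b$ with $b\notin J_i$.

Now start with the zero subgroup and adjoin the rows one at a time, first those
outside $J_t$, then those in $J_t\setminus J_{t-1}$, and so on. The subgroup is
enlarged at least $t-k$ times. Its covolume in its own linear span is initially
$1$ and is never less than $1$. An enlargement which raises the rank multiplies
the covolume by at most $\sqrt k$, and there are at most $k$ of these. Any
other enlargement divides the covolume by at least $2$. Hence
$t-k\leq k+\frac12k\log_2k$, and the result follows since $d+1=t+\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{L1}]
Statement (1) follows from Example \ref{Four} and Theorem \ref{Extremal}.

For (2) we have $\tau_2\geq1$ and $\tau_4\geq3$, and the faces $(*,0,0)$ and
$(0,*,1)$ show that $\tau_3\geq2$. Given a cutting sequence in $[0,1]^d$,
append $0,0,0$ to each word and then add the faces $(0,\ldots,0,*,1,1)$ and
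$(0,\ldots,0,0,*,*)$. The hyperplanes $2x_{d+1}=x_{d+2}$ and $x_{d+2}=x_{d+3}$
show that $\tau_{d+3}\geq\tau_d+2$, and (2) follows by induction.

For (3), Lemma \ref{Lattice} gives $d-\tau_d=\Omega(d/\log d)$. Conversely, let
$r$ be least with $d\leq3^r+r3^{r-1}$. Then $r=\Theta(\log d)$, and minimality
gives $3^r<9d/(r+2)$. For large $d$ Lemma \ref{Tensor} therefore applies, and
$d-\tau_d\leq3^r=O(d/\log d)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Further directions}

The logarithms in Theorem \ref{Main} come only from the choice of levels in
Step 1. They are unnecessary when $\tau=d-1$, by Theorem \ref{Extremal}, and
for the $\ell^\infty$ norm, by \cite{BSTY}. We do not know whether
$\V(n)=\Theta(n^\tau)$ for every polytopic norm, or whether
$(d-\tau_d)\log d/d$ converges. It would also be interesting to find the
exponent for the $\ell^q$ norms with $1<q<\infty$, $q\neq2$. The rigidity
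matrix then varies continuously with the ball, so there is no finite colouring
and the arguments above do not apply.

\end{document}
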